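\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\fa{{\mathfrak a}}
\def\fp{{\mathfrak p}}
\def\fm{{\mathfrak m}}
\def\fo{{\mathfrak o}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\ee{{\varepsilon}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{adef}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Birch and Swinnerton-Dyer rank conjecture\\ for $J_0(p^n)$ with $p\leq 19$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
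The Mordell--Weil rank of the modular Jacobian $J_0(N)$ is expected to equal its analytic rank and, following Brumer, to be about half its dimension. We prove both statements for all powers $N$ of a prime $p\leq 19$, together with the finiteness of the Tate--Shafarevich group and an exact formula for the rank. They follow from showing that no weight two newform of such a level has analytic rank above one. For every regular prime $p$ we obtain the same bound for the newforms of $p$-power level that are Eisenstein at $p$. The proof uses $p$-adic logarithms of Heegner points, the Kummer congruences, and an indivisibility theorem for generalized Bernoulli numbers.
\end{abstract}

\section{Introduction}

The Jacobian $J_0(N)$ of the modular curve $X_0(N)$ is isogenous to a product of abelian varieties $A_f$, attached to the newforms $f=\sum a_mq^m$ of level dividing $N$. Newforms in this paper are normalized, of weight $2$ and with trivial character. Write $\ord(f)$ for the order of vanishing of $L(f,s)$ at $s=1$. The functional equation fixes its parity, and $\ord(f)$ should almost always be $0$ or $1$.

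\begin{conj}\label{con}
\begin{enumerate}
\item[(i)] {\rm (Birch and Swinnerton-Dyer, Tate)} The rank of $J_0(N)(\Q)$ is the order of vanishing of $L(J_0(N),s)$ at $s=1$, and the Tate--Shafarevich group of $J_0(N)$ over $\Q$ is finite.
\item[(ii)] {\rm (Brumer)} The rank of $J_0(N)(\Q)$ is asymptotic to $\frac12\dim J_0(N)$ as $N\to\infty$.
\end{enumerate}
\end{conj}

Part (ii) goes back to \cite{Bru95} and has mostly been studied for prime $N$, where mollified moments bound the rank above and below by constant multiples of the dimension \cite{KMV00}. For prime power levels, Balkanova and Frolenkov \cite{BF18} improved on work of Rouymi and showed that asymptotically at least a quarter of the newforms, counted with harmonic weights, have $\ord(f)=0$. Part (i) is known when $\ord(f)\leq 1$ for \emph{every} newform of level dividing $N$. This can be checked numerically for a given $N$, but it is out of reach of averaging. We know of no earlier proof of (i) for an infinite set of levels.

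\begin{theorem}\label{main}
Let $p\leq 19$ be prime and let $n\geq 1$. Every newform $f$ of level $p^n$ has $\ord(f)\leq 1$.
\end{theorem}

Thus $L(f,1)\neq0$ whenever the root number is $+1$, and $L'(f,1)\neq 0$ whenever it is $-1$. Both parts of Conjecture \ref{con} follow for these levels; see Corollary \ref{bsd}. For example,
\begin{equation}\label{two}
 \rank J_0(2^n)(\Q)=2^{n-4}-\bigl(6-(-1)^n\bigr)2^{\lfloor n/2\rfloor-2}+n\qquad\qquad(n\geq4).
\end{equation}
Some restriction on $p$ is necessary in Theorem \ref{main}, since there is an elliptic curve of conductor $389$ and rank $2$. We do not claim that $19$ is the best bound, and we do not treat the conjectured formula for the leading Taylor coefficient.

Part of the theorem extends to all regular primes. Fix embeddings of $\overline\Q$ in $\C$ and $\C_p$. Unless a modulus is given, congruences between $p$-adic numbers or $q$-series are modulo the maximal ideal $\fm$ of the ring of integers of $\C_p$.

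\begin{adef}\label{eisdef}
Let $r$ be even with $0\leq r<p-1$. A newform of $p$-power level is \emph{Eisenstein of index $r$} if
\[
 a_m\equiv\sum_{de=m}d^{\,r}e^{1-r}\qquad\text{for all $m$ prime to $p$}.
\]
\end{adef}

\begin{theorem}\label{eis}
Let $p$ be any prime and let $f$ be an Eisenstein newform of level $p^n$ and index $r$. Suppose that $r=0$, or that $p$ divides the numerator of neither of the Bernoulli numbers $B_r$ and $B_{2p-2r}$. Then $\ord(f)\leq1$. In particular, if $p$ is regular then $\ord(f)\leq1$ for every Eisenstein newform of $p$-power level.
\end{theorem}

In Sections \ref{pre} and \ref{hee} we attach to $f$ a $p$-adic function $F_f$ of the $j$-invariant, and show that $\ord(f)\leq 1$ if its trace over the CM points of one suitable imaginary quadratic field $K$ is nonzero. As $f$ runs over the newforms of all levels $p^n$, only finitely many reductions of $F_f$ occur. In the Eisenstein case the trace is a product of two Bernoulli numbers modulo $p$ (Section \ref{tra}), and Section \ref{ber} supplies a field $K$ for which this product is nonzero. For $p\leq 19$ there remain $18$ other reductions, which are evaluated in Section \ref{pf}.

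The description of logarithms of Heegner points by $p$-adic modular forms is due to Bertolini, Darmon and Prasanna \cite{BDP13}. The closest work to ours is that of Kriz and Li \cite{KrL19}, who used this description to carry nonvanishing across congruences. Extending results of Mazur \cite{Maz79} and Gross \cite{Gro84}, they proved that the Heegner point of an Eisenstein newform has infinite order when certain quantities attached to $K$ are $p$-adic units. The trace formulas of Sections \ref{hee} and \ref{tra} are in substance cases of their results and of Gross's factorization theorem \cite{Gro80}; we include direct proofs. For $p\leq7$, Theorem \ref{main} could also be obtained by combining their criterion with the reducibility theorems of Tate and Serre, though we have not seen this noted. Our contribution is the existence of a suitable $K$ for every regular prime, the treatment of the non-Eisenstein forms, and the resulting statements about whole Jacobians. In a related direction, Jin \cite{Jin26} has recently used congruences modulo $2$ to show that central values with root number $+1$ never vanish in level one.

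\section{Preliminaries}\label{pre}

\subsection{Functions on the ordinary locus}

Let $\fo$ be the ring of integers of a finite extension of $\Q_p$, large enough to contain the coefficients under discussion. Complete the projective $j$-line over $\fo$ along its special fibre and remove the supersingular points. This gives a smooth affine formal scheme $\operatorname{Spf}V$. Its generic fibre $W$ is a connected affinoid containing the cusp $j=\infty$, and $V[1/p]$ is the ring of $p$-adic modular forms of weight $0$ and level one. The special fibre is integral, so we have the $q$-expansion principle: for nonzero $c\in\fo$, an element of $V[1/p]$ lies in $cV$ if and only if its $q$-expansion lies in $c\,\fo[[q]]$.

Let $N=p^n$. Sending an ordinary curve $E$ to $(E,C_N)$, with $C_N$ the connected part of $E[N]$, defines
\[
 s_N:W\longrightarrow X_0(N).
\]
This map respects $q$-expansions, and $\infty$ is the only cusp in its image. It comes from a map of formal schemes into the smooth locus of the Katz--Mazur model of $X_0(N)$ over $\Z_p$. See \cite[Ch.~3]{Kat73} and \cite[Ch.~13]{KM85}.

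The letter $K$ always denotes an imaginary quadratic field in which $p=\fp\bar\fp$ splits, with $\fp\subset\fm$. Its discriminant, character, class number and number of roots of unity are $D$, $\ee$, $h_K$ and $w_K$. For each ideal $\fa$ the curve $\C/\fa$ has good ordinary reduction, and $s_N(j(\fa))$ is the Heegner point $\C/\fa\to\C/\fp^{-n}\fa$. For $F\in V$ set
\[
 \Tr_K F:=\sum_{[\fa]}F(j(\fa)),
\]
summing over the ideal classes. By the $q$-expansion principle, $\Tr_KF$ modulo $\fm$ depends only on the $q$-expansion of $F$ modulo $\fm$. We therefore also apply $\Tr_K$ to such reduced $q$-expansions.

\subsection{The function $F_f$}

Put $\theta:=q\,d/dq$. A newform $f$ of level $p^n$ is, by way of $s_{p^n}$, a $p$-adic modular form of weight $2$. The operator $\theta$ preserves $p$-adic modular forms and raises weights by $2$; see \cite{Ser73} and \cite[Ch.~V]{Kat76}. Hence the uniform limit
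\[
 F_f:=\lim_{t\to\infty}\theta^{(p-1)p^t-1}f=\sum_{p\nmid m}\frac{a_m}{m}q^m
\]
has weight $0$. Its coefficients are integral, so $F_f\in V$.

Let $E_k$ be the Eisenstein series with constant term $1$. For $k=12,16,18,20$ let $\Delta_k$ be $\Delta$, $\Delta E_4$, $\Delta E_6$, $\Delta E_4^2$, respectively. Also set
\[
 G_r:=\sum_{p\nmid de}d^{\,r-1}e^{-r}q^{de}\in\F_p[[q]].
\]

\begin{prop}\label{list}
Let $f$ be a newform of level $p^n$. If $f$ is Eisenstein of index $r$ then $F_f\equiv G_r$. If $f$ is not Eisenstein and $p\leq19$, then $F_f\equiv\theta^m\Delta_k$ for some $k$ and $m$ with
\begin{equation}\label{km}
 k\in\{12,16,18,20\},\qquad k\leq p+1,\qquad 1\leq m\leq p-1,\qquad (p-1)\mid(k+2m).
\end{equation}
\end{prop}

\begin{proof}
The first statement is immediate. Let $\bar\rho$ be the semisimple mod $\fm$ Galois representation of $f$. It is unramified outside $p$ and its determinant is the mod $p$ cyclotomic character $\bar\omega$. If $\bar\rho$ is reducible then it is a sum of two powers of $\bar\omega$. We may write it as $\bar\omega^r\oplus\bar\omega^{1-r}$ with $r$ even, so $f$ is Eisenstein.

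Suppose that $\bar\rho$ is irreducible. Then $p\geq5$, by the theorems of Tate \cite{Tat94} and Serre \cite[p.~710]{Ser86}. Powers of $p$ may be removed from the level at the cost of changing the weight \cite[Thm.~2.1]{Rib94}. After a twist by a power of $\bar\omega$, the weight may be taken to be at most $p+1$ \cite[Thm.~3.4]{Edi92}. The only normalized level one cusp forms of weight at most $20$, in characteristic $p\geq5$, are the reductions of the four forms $\Delta_k$. So $\bar\rho\cong\bar\rho_{\Delta_k}\otimes\bar\omega^{m+1}$ with $k\leq p+1$ and $1\leq m\leq p-1$. Comparing determinants gives $(p-1)\mid(k+2m)$, and comparing Euler factors away from $p$ gives $F_f\equiv\theta^m\Delta_k$.
\end{proof}

\section{Expressing Heegner points in terms of $F_f$}\label{hee}

For a cusp form $g$ of weight $2$ on $\Gamma_0(N)$ with algebraic coefficients, let $\log_g:J_0(N)(\C_p)\to\C_p$ be the locally analytic homomorphism whose differential corresponds to $g\,dq/q$. For $N=p^n$ put
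\[
 y_K:=\sum_{[\fa]}\bigl[s_N(j(\fa))-\infty\bigr]\in J_0(N)(K).
\]
We use the Gross--Zagier formula \cite{GZ86} in the version \cite[Thm.~1.1]{CST14}, which allows every discriminant $D$. For a newform $f$ of level $N$, it says that $L(f,s)L(f\otimes\ee,s)$ vanishes at $s=1$, with derivative a positive multiple of the N\'eron--Tate height of the $f$-isotypic component of $y_K$.

\begin{prop}\label{crit}
For a newform $f$ of level $N=p^n$,
\begin{equation}\label{logy}
 \Tr_KF_f=\Bigl(1-\frac{a_p}{p}\Bigr)\log_f(y_K).
\end{equation}
If $\Tr_KF_f\neq0$ for some $K$, then $\ord(f)\leq1$.
\end{prop}

\begin{proof}
The form $g(\tau):=f(\tau)-a_pf(p\tau)=\sum_{p\nmid m}a_mq^m$ has level $pN$ and is killed by $U_p$. For $x\in W$ set
\[
 \lambda(x):=\log_g\bigl[s_{pN}(x)-\infty\bigr].
\]
By the N\'eron mapping property, each residue disc of $W$ is sent into a single residue disc of the N\'eron model of $J_0(pN)$. That disc is a translate of the formal group, so $\lambda$ is given on each residue disc of $W$ by a convergent power series. Both $d\lambda$ and $dF_f$ equal $s_{pN}^*(g\,dq/q)$, the latter by comparing $q$-expansions. Hence $\lambda-F_f$ is constant on each residue disc.

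Now let $x=j(E)$, where $E$ has good ordinary reduction. Let $x_1,\dots,x_p$ be the $j$-invariants of the quotients of $E$ by its $p$ subgroups of order $p$ other than $C_p$. The correspondence $U_p$ sends $s_{pN}(x)$ to $\sum_i s_{pN}(x_i)$ and $\infty$ to $p\infty$. So $U_pg=0$ implies $\sum_i\lambda(x_i)=0$. Also $\sum_iF_f(x_i)=p\,(U_pF_f)(x)=0$, since $U_p$ acts on $V$ by the usual formula on $q$-expansions \cite[Sect.~3.11]{Kat73}. But $x_i^p\equiv x$ for each $i$, so all the $x_i$ lie in one residue disc. The constant value of $\lambda-F_f$ on this disc is therefore $0$. Every disc of good ordinary reduction arises in this way, so $\lambda=F_f$ at all the points $j(\fa)$.

The maps $\pi_1,\pi_2:X_0(pN)\to X_0(N)$ given by $\tau\mapsto\tau$ and $\tau\mapsto p\tau$ send $s_{pN}(j(\fa))$ to $s_N(j(\fa))$ and $s_N(j(\fp^{-1}\fa))$. Since
\[
 g\,\frac{dq}q=\Bigl(\pi_1^*-\frac{a_p}p\pi_2^*\Bigr)f\,\frac{dq}q,
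\]
summing over the ideal classes gives \eqref{logy}.

Finally, $\log_f(T_\ell\, y)=a_\ell\log_f(y)$ for primes $\ell\neq p$. So if \eqref{logy} is nonzero, the $f$-isotypic component of $y_K$ in $J_0(N)(K)\otimes\overline\Q$ is nonzero. Then $L(f,s)L(f\otimes\ee,s)$ has a simple zero at $s=1$, and $\ord(f)\leq1$.
\end{proof}

\section{Traces in the Eisenstein case}\label{tra}

Each $G_r$ lifts to a combination of logarithms of modular units, and this allows its traces to be computed. Let $\log_p$ be the Iwasawa logarithm, which vanishes on roots of unity.

\begin{prop}\label{zero}
For every prime $p$, the field $K=\Q(\sqrt{1-4p})$ has $p$ split and $\Tr_KG_0\neq0$.
\end{prop}

\begin{proof}
The roots $\pi$, $\bar\pi$ of $X^2-X+p$ are coprime, so $p$ splits. Label them so that $\fp=(\pi)$. The function
\[
 U(\tau):=\frac{\Delta(\tau)^p\,\Delta(p^2\tau)}{\Delta(p\tau)^{p+1}}
\]
is a modular unit on $X_0(p^2)$ with $q$-expansion in $1+pq\Z[[q]]$. Its pullback to $W$ therefore lies in $1+pV$, and the series for its logarithm converges in $V[1/p]$. The product formula for $\Delta$ gives
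\[
 \log U=-24p\,\cG_0,\qquad\qquad \cG_0:=\sum_{p\nmid de}\frac{q^{de}}{d}\equiv G_0 .
\]
If $\tau$ represents $s_{p^2}(j(\fa))$ and $\Lambda=\Z\tau+\Z$, then $\Z p^t\tau+\Z=p^t\fp^{-t}\Lambda=\bar\pi^t\Lambda$ for $t=1,2$. So $\Delta(p^t\tau)=\bar\pi^{-12t}\Delta(\tau)$ and $U(\tau)=\bar\pi^{12(p-1)}$. Hence
\[
 \Tr_K\cG_0=-h_K\,\frac{p-1}{2p}\log_p\bar\pi .
\]
In $\Z_p$ we have $\bar\pi=1-p-\pi^2$. This is $1-p$ modulo $p^2$ for odd $p$, and $3$ modulo $8$ for $p=2$. In both cases $(\log_p\bar\pi)/2p$ is a unit.

It remains to see that $h_K<p$. We have $h_K=1$ for $p=2,3$. A reduced form of discriminant $D$ has first coefficient $a<\sqrt{4p/3}$, and for each $a$ there are at most $a$ choices of middle coefficient. So $h_K<2p/3+\sqrt{p/3}<p$ for $p\geq5$.
\end{proof}

Now let $p\geq5$ and let $\omega$ be the Teichm\"uller character. We need the Kummer congruences in the following form \cite[Thm.~5.11, Cor.~5.13]{Was97}. For an even Dirichlet character $\psi$, the Kubota--Leopoldt function satisfies
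\begin{equation}\label{kl}
 L_p(1-k,\psi)=\bigl(1-\psi\omega^{-k}(p)p^{k-1}\bigr)L(1-k,\psi\omega^{-k})\qquad\qquad(k\geq1).
\end{equation}
If $\psi\neq1$ has conductor not divisible by $p^2$, then the values of $L_p(s,\psi)$ at the integers are $p$-integral and all congruent to each other.

\begin{prop}\label{fact}
Let $r$ be even with $2\leq r\leq p-3$, and put $k=p-r$. Then for every $K$,
\[
 \Tr_KG_r\equiv\frac{w_K}{8}\,D^{r/2}\,\zeta(1-r)\,L(1-k,\ee).
\]
\end{prop}

\begin{proof}
Following Gross \cite{Gro80}, we compare elliptic and cyclotomic units. Let $a,b,c,t$ range over $(\Z/p\Z)^\times$. Put $\chi:=\omega^r$, $\xi:=e^{2\pi i/p}$ and $\gamma:=\sum_c\bar\chi(c)\xi^c$.

For a lattice $\Lambda$ and $z\in p^{-1}\Lambda\setminus\Lambda$, let $\varphi(z,\Lambda)$ be the $12p$-th power of the Siegel function \cite[Ch.~2]{KuL81}. It depends only on the homothety class of $(z\bmod\Lambda,\Lambda)$, and its complex conjugate is $\varphi(\bar z,\bar\Lambda)$. Kronecker's second limit formula, written at $s=0$ as in \cite{Sta80}, is
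\begin{equation}\label{kron}
 \sum_{v\in\Lambda}|z+v|^{-2s}=-\frac{\log|\varphi(z,\Lambda)|}{6p}\,s+O(s^2).
\end{equation}

\medskip
{\bf Modular units.} Define
\[
 U_c(\tau):=\prod_{ab=c}\varphi\bigl(a\tau+b/p,\ \Z p\tau+\Z\bigr).
\]
An element of $\Gamma_0(p^2)$ acts on $p\tau$ by a matrix of $\mathrm{SL}_2(\Z)$ that is diagonal modulo $p$, so it permutes the factors. Thus $U_c$ is a modular unit on $X_0(p^2)$. By the product expansion of the Siegel function, $U_c$ equals
\[
 \prod_{e\geq1,\ p\nmid e}\bigl(1-\xi^{c/e}q^e\bigr)^{24p}
\]
times a root of unity and a power of $q$ independent of $c$. Here $c/e$ is computed modulo $p$. The pullback of $U_c/U_1$ to $W$ is therefore a root of unity times an element of $1+(1-\xi)V$. Taking logarithms as before,
\begin{equation}\label{logu}
 \sum_c\bar\chi(c)\log_p\frac{U_c}{U_1}=-24p\,\gamma\,\cG_r,\qquad\qquad
 \cG_r:=\sum_{p\nmid de}\frac{\chi(d)\bar\chi(e)}{d}q^{de}\equiv G_r .
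\end{equation}

\medskip
{\bf Values at Heegner points.} There is an integer $\beta$ with $\beta^2\equiv D \bmod 4p^2$ such that each $s_{p^2}(j(\fa))$ is represented by a root $\tau$ of an integral equation $p^2A\tau^2+B\tau+C=0$ of discriminant $D$, with $B\equiv\beta\bmod 2p^2$ \cite[Sect.~II.1]{GZ86}. The lattice $\Lambda=\Z p\tau+\Z$ is a fractional ideal in the class of $\fp^{-1}\fa$. For $z=a\tau+b/p$, the integral ideal $pz\Lambda^{-1}$ has norm
\[
 pAb^2-Bab+pCa^2\equiv-\beta ab \pmod p.
\]
So the product of the values of $U_c$ at all these Heegner points is $u_{-\beta c}$, where
\[
 u_t:=\prod_{[\Lambda]}\ \prod_{\substack{z\in p^{-1}\Lambda/\Lambda\\ \Nm(pz\Lambda^{-1})\equiv t\bmod p}}\varphi(z,\Lambda)
\]
and $[\Lambda]$ runs over the ideal classes. Each $u_t$ is a nonzero algebraic number. It is real, because complex conjugation permutes its factors. As $\chi$ is even and nontrivial, \eqref{logu} gives
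\begin{equation}\label{tru}
 -24p\,\gamma\,\Tr_K\cG_r=\chi(\beta)\sum_t\bar\chi(t)\log_pu_t .
\end{equation}

\medskip
{\bf Comparison with cyclotomic units.} Let $\zeta_K(s;t)$, $\zeta(s;t)$ and $L(s;t)$ be the parts of the Dirichlet series $\zeta_K(s)$, $\zeta(s)$ and $L(s,\ee)$ supported on integers congruent to $t$ modulo $p$. Then
\[
 \zeta_K(s;t)+\zeta_K(s;-t)=\sum_{ab=t}\bigl(\zeta(s;a)+\zeta(s;-a)\bigr)L(s;b).
\]
By \eqref{kron}, $w_K\zeta_K'(0;t)=-(\log|u_t|)/6p$. By Lerch's formula, $\zeta(s;a)+\zeta(s;-a)$ vanishes at $s=0$ with derivative $-\log|1-\xi^a|$. Therefore
\[
 \log|u_tu_{-t}|=6p\,w_K\sum_{ab=t}L(0;b)\log|1-\xi^a| .
\]
The numbers $L(0;b)$ are rational, and $u_t$ and $1-\xi^a$ differ from their absolute values by roots of unity. Clearing denominators and exponentiating gives a multiplicative relation between algebraic numbers, to which we may apply $\log_p$:
\[
 \log_p(u_tu_{-t})=6p\,w_K\sum_{ab=t}L(0;b)\log_p(1-\xi^a).
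\]
Multiply by $\bar\chi(t)$ and sum over $t$. Leopoldt's formula \cite[Thm.~5.18]{Was97} states that $\sum_a\bar\chi(a)\log_p(1-\xi^a)=-\gamma L_p(1,\chi)$. With \eqref{tru} we obtain
\[
 \Tr_K\cG_r=\frac{w_K}8\,\chi(\beta)\,L_p(1,\chi)\,L(0,\bar\chi\ee).
\]
Lastly $\chi(\beta)\equiv D^{r/2}$, while the Kummer congruences give
\[
 L_p(1,\chi)\equiv L_p(1-r,\chi)\equiv\zeta(1-r),\qquad
 L(0,\bar\chi\ee)=L_p(0,\ee\omega^k)\equiv L(1-k,\ee).\qedhere
\]
\end{proof}

For example, if $p=5$ then $G_2$ is the reduction of $1/j$. With $K=\Q(i)$, the proposition becomes the congruence $1/1728\equiv\frac48(-4)(-\frac1{12})(-\frac12)$ modulo $5$, and both sides are $2$.

\section{Indivisibility of generalized Bernoulli numbers}\label{ber}

To apply Proposition \ref{fact} we need $L(1-k,\ee)=-B_{k,\ee}/k$ to be a unit for a field in which $p$ itself splits.

\begin{theorem}\label{indiv}
Let $p\geq5$ be prime and let $k$ be odd with $3\leq k\leq p-2$. Suppose that $p$ does not divide the numerator of $B_{2k}$. Then there is an imaginary quadratic field in which $p$ splits and for which $L(1-k,\ee)$ is a $p$-adic unit.
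\end{theorem}

The proof uses the $\theta$-cycles of Tate and Jochnowitz \cite{Joc82}, in the way they were used to rule out Ramanujan congruences in \cite{KO92,AB03}. We first recall the filtration in half-integral weight; see also \cite{ACR09}.

For $\kappa\in\frac12\Z$, let $M_\kappa$ be the module of forms on $\Gamma_0(4)$ with coefficients in $\Z_{(p)}$ that transform like $(\sum_{m\in\Z}q^{m^2})^{2\kappa}$. The ring $\bigoplus M_\kappa$ is a polynomial ring on two generators, of weights $\frac12$ and $2$ \cite{Coh75}. Let $A$ and $B$ be the reductions of $E_{p-1}$ and $E_{p+1}$ in this ring modulo $p$. Their $q$-expansions are $1$ and $E_2$, and $A$ is squarefree and prime to $B$ \cite{Kat77}.

Two reduced forms with the same nonzero $q$-expansion differ by a power of $A$. In even integral weight this is standard \cite{Kat77}, and the general case follows by taking fourth powers and using unique factorization. For a nonzero reduced $q$-expansion $h$, let $w(h)\geq0$ be the least weight in which it occurs. This is the weight of its representative that is not divisible by $A$. If $\phi\in M_\kappa$ then $\partial\phi:=\theta\phi-\frac\kappa{12}E_2\phi$ lies in $M_{\kappa+2}$, and $\theta\phi\equiv A\,\partial\phi+\frac\kappa{12}B\phi$. Hence, when $\theta h\neq0$,
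\begin{equation}\label{fil}
 w(\theta h)=w(h)+p+1-s(p-1)
\end{equation}
for an integer $s\geq0$, and $s>0$ if and only if $p\mid 2w(h)$.

\begin{proof}[Proof of Theorem \ref{indiv}]
Cohen \cite{Coh75} constructed a modular form $H=\sum_{m\geq0}H(k,m)q^m$ of weight $k+\frac12$ on $\Gamma_0(4)$ with the following coefficients. The constant term is $\zeta(1-2k)$. If $-m$ is a negative discriminant, then $H(k,m)$ is an integer multiple of $L(1-k,\psi)$, where $\psi$ is the character of $\Q(\sqrt{-m})$. The other coefficients are zero.

\medskip
{\bf Denominators.} By \eqref{kl}, $L(1-k,\psi)$ is $p$-integral unless $\psi\omega^k=1$. In that case $p=2k+1$, the field is $\Q(\sqrt{-p})$, and the valuation is $-1$ because of the pole of the $p$-adic zeta function. By the von Staudt--Clausen theorem, $\zeta(1-2k)$ has valuation $-1$ if $p=2k+1$. Otherwise it is a unit, by our hypothesis. So in all cases $H^*:=(2k+1)H$ is $p$-integral with unit constant term.

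Any coefficient of $H$ that is not $p$-integral has index divisible by $p$. Thus $\theta H$ is $p$-integral, and so is $\partial H=\theta H-\frac1{24}E_2H^*$. The reduction $h$ of $\theta H$ is then represented by $A\,\partial H+\frac1{24}BH^*$. The reduction of $H^*$ is nonzero and has weight less than $p-1$, so it is not divisible by $A$. Therefore $h\neq0$ and
\begin{equation}\label{w0}
 w(h)=k+\tfrac12+p+1<2(p+1).
\end{equation}

\medskip
{\bf The $\theta$-cycle.} Suppose the theorem is false. Then $h$ is supported on those $m$ with $\bigl(\frac{-m}p\bigr)=-1$. With $\nu:=(p-1)/2$, this gives $\theta^\nu h=\pm h$. The sequence $w_t:=w(\theta^th)$ therefore has period $\nu$, and we extend it periodically to all $t\in\Z$. Let $s_t$ be the integer in \eqref{fil} for the step from $w_t$ to $w_{t+1}$. Call $t$ a \emph{fall} if $s_t>0$, or equivalently if $p\mid 2w_t$. Summing \eqref{fil} over a period shows that
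\[
 s_0+\dots+s_{\nu-1}=\nu+1 .
\]
If $t<t'$ are consecutive falls, then $w_{t'}-w_t=(t'-t)(p+1)-s_t(p-1)$, so $p$ divides $t'-t+s_t$. Hence $t'-t\geq p-(\nu+1)=\nu$. The falls thus form a single residue class modulo $\nu$.

If neither $-1$ nor $-2$ were a fall, then \eqref{w0} would give $w_{-2}=w_0-2(p+1)<0$. So the least nonnegative fall is $t=\nu-1$ or $t=\nu-2$. For this $t$,
\[
 0\equiv 2w_t=2k+1+2(t+1)(p+1)\equiv 2k\ \text{ or }\ 2k-2\pmod p .
\]
Both are impossible, since $3\leq k\leq p-2$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{eis}}\label{pf}

\begin{proof}[Proof of Theorem \ref{eis}]
By Propositions \ref{list} and \ref{crit}, it is enough to find $K$ with $\Tr_KG_r\neq0$. For $r=0$ use Proposition \ref{zero}. For $r\neq0$, the value $\zeta(1-r)=-B_r/r$ is a unit by hypothesis. Theorem \ref{indiv} with $k=p-r$ then provides a field for which the right side in Proposition \ref{fact} is a unit.

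If $p$ is regular, the hypotheses always hold. Indeed, either $2k=p-1$ and $p$ divides the denominator of $B_{2k}$, or the Kummer congruences give $B_{2k}/2k\equiv B_e/e\not\equiv0$ for some even $e$ with $2\leq e\leq p-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The primes $p\leq19$ are regular, so Theorem \ref{eis} covers the Eisenstein newforms. By Propositions \ref{list} and \ref{crit}, it remains to show for $p=11,13,17,19$ that each $\theta^m\Delta_k$ allowed by \eqref{km} has a nonzero trace modulo $p$. We use fields of class number one, so that the trace is a single value. This value is a Taylor coefficient at a CM point, and it can be found recursively as in \cite{RVZ93,OR13}.

\medskip
{\bf Reduction to a recursion.} Write $Q=E_4$ and $R=E_6$, and regard $A$ and $B$ as elements of $\F_p[Q,R]$. In the graded ring $S:=\F_p[Q,R,1/A]$ put $P:=B/A$. The $q$-expansion map is injective on each graded piece of $S$ and sends $P$ to $E_2$. By Ramanujan's equations, $12\theta$ acts on $S$ as the derivation with
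\begin{equation}\label{ode}
 P'=P^2-Q,\qquad Q'=4(PQ-R),\qquad R'=6(PR-Q^2).
\end{equation}
The weight $0$ function with the same $q$-expansion as $\theta^m\Delta_k$ is $A^{-(k+2m)/(p-1)}\theta^m\Delta_k$.

Let $(Q_0,R_0)\in\F_p^2$ be a point at which $j=1728Q^3/(Q^3-R^2)$ takes an ordinary value, so that $A(Q_0,R_0)\neq0$. The map
\[
 \phi\longmapsto\sum_{m=0}^{p-1}\bigl((12\theta)^m\phi\bigr)(Q_0,R_0)\,\frac{z^m}{m!}
\]
is a ring homomorphism from $S$ to $\F_p[z]/(z^p)$. The images of $P$, $Q$, $R$ are determined term by term from their constant terms $P_0$, $Q_0$, $R_0$ and the equations \eqref{ode}, read with $'=d/dz$. Put $\cD:=R^2-Q^3=-1728\Delta$. We must show that the coefficient $c(k,m)$ of $z^m$ in
\[
 \cD,\qquad \cD Q,\qquad \cD R,\qquad \cD Q^2\qquad\qquad(k=12,\ 16,\ 18,\ 20)
\]
is nonzero for each pair $(k,m)$ in \eqref{km}.

\medskip
{\bf The initial values.} For $p=11$ take $K=\Q(\sqrt{-7})$, with $j=-3375\equiv2$. Here $A=QR$ and $B=5Q^3+7R^2$, and we may use $(P_0,Q_0,R_0)=(6,2,2)$.

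For $p=13$ and $19$ take $K=\Q(\sqrt{-3})$, with $j=0$. The weight of $B$ forces $Q\mid B$, so we may use $(P_0,Q_0,R_0)=(0,0,1)$.

For $p=17$ take $K=\Q(i)$, with $j=1728$. Now $R\mid B$, so we may use $(P_0,Q_0,R_0)=(0,-1,0)$. In each case $p$ splits in $K$.

\medskip
{\bf The coefficients.} Write $[c_0,c_1,c_2,\dots]$ for a series beginning $c_0+c_1u+c_2u^2+\cdots$. Solving \eqref{ode} modulo $p$ gives
\[
\begin{array}{c|ll}
 p=11 & P=[6,1,8,2,9,9,4,4,4,7], & Q=[2,7,3,4,10,2,10,6,9,2],\\
 u=z  & R=[2,4,5,0,2,5,1,9,0,5], & \cD=[7,9,3,2,6,0,3,9,3,5],\\[2pt]\hline
 p=13 & P=z^2[2,2,10,0], & Q=z[9,7,6,5],\\
 u=z^3& R=[1,11,2,6,2], & \cD=[1,8,10,5,6],\\[2pt]\hline
 p=17 & P=z[1,14,12,2,10,10,7,15], & Q=[16,10,2,2,12,8,2,7,9],\\
 u=z^2& R=z[11,11,8,5,3,16,2,10], & \cD=[1,6,9,6,3,2,0,3,10],\\[2pt]\hline
 p=19 & P=z^2[2,12,4,9,18,11], & Q=z[15,1,16,4,13,3],\\
 u=z^3& R=[1,10,2,18,7,6,0], & \cD=[1,8,18,4,18,3,9].
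\end{array}
\]
As a check, the series for $A$ must be constant, since $\theta A=0$. For the four primes, $A$ equals $QR$, $R^2-6\cD$, $Q(R^2-8\cD)$ and $R(R^2-8\cD)$, respectively.

For each $p$ and $k$, exactly two values $m_1<m_2$ satisfy \eqref{km}. Multiplying the series above, we find
\[
\begin{array}{c|c|c|ccc|cccc}
 p        & 11 & 13 & 17&17&17 & 19&19&19&19\\
 k        & 12 & 12 & 12&16&18 & 12&16&18&20\\\hline
 m_1      & 4  & 6  & 2 &8 &7  & 3 &1 &9 &8\\
 c(k,m_1) & 6  & 10 & 6 &14&14 & 8 &15&9 &2\\\hline
 m_2      & 9  & 12 & 10&16&15 & 12&10&18&17\\
 c(k,m_2) & 5  & 6  & 2 &7 &10 & 18&1 &17&8
\end{array}
\]
All $18$ coefficients are nonzero modulo $p$, and Theorem \ref{main} follows.
\end{proof}

\section{Formulas for the rank}\label{rk}

The work of Gross--Zagier \cite{GZ86} and Kolyvagin--Logachev \cite{KoL89} shows that if $\ord(f)\leq1$, then
\begin{equation}\label{gzk}
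 \rank A_f(\Q)=\ord_{s=1}L(A_f,s)=\ord(f)\dim A_f
\end{equation}
and the Tate--Shafarevich group of $A_f$ is finite; see also \cite[Thm.~A]{Zha01}. This applies to every newform in Theorems \ref{main} and \ref{eis}.

Let $g_n:=\dim J_0(p^n)$, and let $t_n$ be the trace of the Fricke involution on $S_2(\Gamma_0(p^n))$. Then $t_n=0$ for $p^n\leq4$. Otherwise, Fricke's count of the fixed points gives
\begin{equation}\label{tn}
 t_n=1-\tfrac12\bigl(h(-4p^n)+h(-p^n)\bigr).
\end{equation}
Here $h(d)$ is the class number of the order of discriminant $d$, and is $0$ if $d$ is not a discriminant.

\begin{cor}\label{bsd}
Let $p\leq19$ be prime and let $n\geq1$. The Tate--Shafarevich group of $J_0(p^n)$ over $\Q$ is finite, and
\begin{equation}\label{rkf}
 \rank J_0(p^n)(\Q)=\ord_{s=1}L(J_0(p^n),s)=\frac{g_n+t_n}2+\sum_{m=1}^{n-1}t_m=\frac{g_n}2+O(p^{n/2}).
\end{equation}
In particular, both parts of Conjecture \ref{con} hold for the powers of these primes.
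\end{cor}

\begin{proof}
Finiteness and the first equality follow from Theorem \ref{main} and \eqref{gzk}, as both are preserved by isogenies.

Let $f$ be a newform of level $p^c$ with Fricke eigenvalue $\eta_f$. Its root number is $-\eta_f$, so $\ord(f)=(1+\eta_f)/2$. In level $p^m$ it contributes the $m-c+1$ forms $f(p^e\tau)$, with $0\leq e\leq m-c$. Up to scalars the Fricke involution reverses their order. Its trace on their span is $\eta_f$ if $m-c$ is even, and $0$ otherwise. So the sum of $\eta_f$ over the newforms of level $p^c$ is $t_c-t_{c-2}$, where $t_0=t_{-1}=0$. The analytic rank is therefore
\[
 \frac{g_n}2+\frac12\sum_{c=1}^n(n-c+1)(t_c-t_{c-2})=\frac{g_n+t_n}2+\sum_{m=1}^{n-1}t_m .
\]
Finally $t_m=O(p^{m/2})$, by \eqref{tn} and the class number formula for orders, while $g_n$ grows like a constant times $p^n$.
\end{proof}

For $p=2$ and $n\geq3$ we have
\[
 g_n=2^{n-3}+1-2^{\lfloor n/2\rfloor-1}-2^{\lfloor (n-1)/2\rfloor-1},\qquad\qquad t_n=1-2^{\lfloor(n-3)/2\rfloor}.
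\]
Substituting these in \eqref{rkf} gives \eqref{two}. The ranks of $J_0(2^n)(\Q)$ for $n=7,8,9,10$ are $1,4,13,34$.

\begin{cor}
Let $p\leq19$ be prime.
\begin{enumerate}
\item[(i)] Let $X/\Q$ be an abelian variety with good reduction outside $p$, such that $\operatorname{End}_\Q(X)\otimes\Q$ contains a totally real field of degree $\dim X$. Then the Mordell--Weil and analytic ranks of $X$ agree and are $0$ or $\dim X$, and its Tate--Shafarevich group is finite.
\item[(ii)] For odd $p$ and every $n\geq1$, the Jacobian of the non-split Cartan modular curve $X_{\rm ns}^+(p^n)$ has Mordell--Weil rank over $\Q$ equal to its dimension.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{Rib92,KW09}, $X$ is isogenous to a power of some $A_f$. The character of $f$ is trivial because the field is totally real, and its level is a power of $p$ because of the good reduction. By \cite{Che04}, the Jacobian in (ii) is isogenous to a product of varieties $A_f$ with $f$ of $p$-power level and $\eta_f=1$. Both statements now follow from Theorem \ref{main} and \eqref{gzk}.
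\end{proof}

\end{document}
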